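\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\sff}{\mathsf f}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\title{Note on Iwasawa periods for Hilbert modular forms\\ at non-split primes}
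\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Throughout, $p$ is an odd prime and $F$ is a totally real field of degree $d$
in which $p$ is unramified. We write $\Gamma$ for the Galois group of the
cyclotomic $\Zp$-extension of $F$ and $\gamma$ for the generator fixed in
\S\ref{sec:MT}. Put $\Lambda=\Zp[[X]]$ and $[a]=(1+X)^a$ for $a\in\Zp$. Let
$\varphi$ be the endomorphism $[a]\mapsto[pa]$ of $\Lambda$, and let
$\omega_n=\varphi^n(X)$. We embed $\overline\Q$ in $\mathbb C$ and in $\Cp$,
and normalise the valuation by $\ord p=1$.

Let $f$ be a Hilbert newform over $F$ with trivial central character and even
weights $k_\sigma\ge2$. Its level is arbitrary, also at $p$. Put
$w_f=\sum_\sigma(k_\sigma/2-1)$. Let $\psi$ be a Hecke character of finite
order, at most tamely ramified above $p$. Modular symbols provide a period
$\Omega_\psi$, a ring of $p$-adic integers $\cO_\psi$, and \emph{Mazur--Tate
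elements} $\theta_n^\psi\in\cO_\psi[X]/\omega_n$. If $\chi$ is a character of
$\Gamma$ of order $p^n>1$, then $\theta^\psi_n(\chi(\gamma)-1)$ is, up to a
root of unity,
\begin{equation}\label{Lalg}
\cL(\psi,\chi)=p^{(n+1)w_f}\,G_p(\psi\chi^{-1})\,
\frac{L(\tfrac12,f\otimes\psi\chi^{-1})}{\Omega_\psi}.
\end{equation}
Here $G_p$ is the Gauss sum modulo $p^{n+1}$, and the Euler factors at the
primes where $\psi\chi$ ramifies are omitted.

In \cite{PR23}, Perrin-Riou attaches to a filtered $\varphi$-module a basis of
\emph{Iwasawa periods}. It is an infinite product of matrices, one for each
layer of the tower, and $p$-adic $L$-functions are expected to have bounded
coordinates in it. The model is the theorem of Pollack and Sprung
\cite{Pol,Spr} for $F=\Q$, weight $2$ and level prime to $p$: there is a row
$L$ of two bounded series with
\[
\theta_n\equiv L\,A\,\varphi(A)\cdots\varphi^{n-1}(A)\binom10 \bmod\omega_n,
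\qquad A=\begin{pmatrix}a_p&-\omega_1/\omega_0\\1&0\end{pmatrix}.
\]
This is a consequence of the Hecke relation at $p$. The argument breaks down
at primes of degree greater than one. If $p$ is inert in $F$, the Hecke
relation reads
\begin{equation}\label{hecke}
\theta_{n+1}\equiv a_p\theta_n-p^{d-1}(\omega_n/\omega_{n-1})\,\theta_{n-1}\bmod\omega_n .
\end{equation}
For $d\ge2$ and $p\mid a_p$ the right side is divisible by $p$. Since $p$ lies
in the ideal $(\omega_n,\omega_{n+1}/\omega_n)$, \emph{every} sequence of
multiples of $p$ then occurs as the sequence of values $\theta_n(\zeta_{p^n}-1)$
of an integral solution of \eqref{hecke}. We show that the true Mazur--Tate
elements satisfy further relations, and that these restore the product formula
modulo every power of $p$.

\begin{main}\label{main}
Assume that the residual Galois representation of $f$ has non-solvable image.
Let $s\ge1$.
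\begin{enumerate}
\item There are integers $r,m$, a matrix $A\in M_r(\Lambda)$ with
$\det A\notin p\Lambda$, and a column $b\in\Zp^r$, all independent of $\psi$,
with the following property. For every $\psi$ there is a row
$L^\psi\in\cO_\psi[[X]]^r$ such that, for all $n\ge m$,
\[
\theta^\psi_n\equiv L^\psi\,\varphi^m(A)\,\varphi^{m+1}(A)\cdots\varphi^{n-1}(A)\,b
\mod (p^s,\omega_n).
\]
\item Fix $\psi$, and characters $\chi_n$ of order $p^n$ with
$\chi_{n+1}^p=\chi_n$. There are periodic sequences of rational numbers
$(\mu_n)$, $(\lambda_n)$ such that, for $n$ large,
\[
\min\bigl(s,\ \ord\cL(\psi,\chi_n)\bigr)=\mu_n+\lambda_np^{-n}.
\]
\item Either $\ord\cL(\psi,\chi_n)\to\infty$, or there are rational numbers
$\mu,\lambda$ and an infinite arithmetic progression of $n$ on which
$\cL(\psi,\chi_n)$ is non-zero and has valuation exactly $\mu+\lambda p^{-n}$.
\end{enumerate}
\end{main}

Nothing is assumed on the slope of $f$, which may be infinite, or on the
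splitting of $p$.

The new relations come from the completed cohomology of the Hilbert modular
variety. The element $\theta_n$ is obtained by summing the translates of a
vector over the units of norm one in $\cO_F\otimes\Zp$. Near $1$, this group
is approximated by the additive group of elements of trace zero. For the
additive group we prove that the corresponding sums span an artinian
$\Lambda$-module, using the fact that the Casimir operators act by scalars.
This module is finitely presented over a skew polynomial ring. Its finitely
many relations involve only finitely many smooth vectors, so they hold
exactly for the multiplicative group once $n$ is large.

Over $\Q$, formulas of the type (2) go back to Kurihara, Perrin-Riou and
Pollack \cite{Kur,PR03,Pol}; see \cite{LLZ,PW} for higher weights. Over
totally real fields, $p$-adic $L$-functions of finite slope are constructed in
\cite{BH}, and signed functions for vanishing Hecke eigenvalues are considered
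in \cite{PS}. For general motives, bounded functions are defined in \cite{BL}
assuming Perrin-Riou's conjectures. We know of no earlier result like
Theorem~\ref{main} for arbitrary slope at primes of higher degree.

Several of our tools are borrowed. The operator $\Phi$ of \S\ref{sec:traces}
is Breuil's \cite{Br}. Passing from a Casimir operator to equations modulo $p$
is the method of \cite{DPS23,Sor}. The division argument in
Proposition~\ref{modp} is a variant of the microlocalisation of \cite{BHHMS},
and Lemma~\ref{fp} follows Emerton \cite{Em08}. Linearising the norm on small
balls is modelled on Colmez's direct images \cite{Col}.

The first section proves the finiteness theorem for an arbitrary Banach
representation with infinitesimal character. The second builds the periods and
computes their values at roots of unity. The third treats Hilbert modular
forms.

We stop short of the full conjectural picture in two respects. First, $r$, $m$
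and $A$ depend on $s$, and we do not identify our periods with those that
\cite{PR23} attaches to the Galois representation of $f$. Second, we do not
rule out the first alternative in (3). Even at ordinary primes, doing so
amounts to the open problem of showing that the $p$-adic $L$-function is
non-zero. At other primes we also do not show that this alternative forces the
values to vanish.

\section{Construction of artinian $\Lambda$-modules}

Put $\fo=\cO_F\otimes\Zp$, $K=\fo[1/p]$ and $\fo_1=\ker(\Tr:\fo\to\Zp)$.
Choose a basis $a_1,\dots,a_d$ of $\fo$ with $\Tr a_1=1$ and
$a_2,\dots,a_d\in\fo_1$. The dual basis $(a_i^*)$ for the trace form is also a
basis of $\fo$, and $a_1^*=1$. In $G=\mathrm{PGL}_2(K)$ write
\[
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
h(a)=\begin{pmatrix}a&0\\0&1\end{pmatrix},\quad
\bar u(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad t=h(p).
\]
For $c\ge1$, the principal congruence subgroup $J_c$ of level $p^c$ is a
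uniform pro-$p$ group with basis $u(p^ca_i)$, $h(\exp p^ca_i)$,
$\bar u(p^ca_i)$.

Let $E$ be a finite extension of $\Q_p$ receiving all $d$ homomorphisms
$\sigma:K\to\overline\Q_p$. Let $\cO$, $\varpi$, $\F$ be its ring of integers,
a uniformiser and its residue field. Let $\mathbf e(a)$, $\mathbf h(a)$,
$\mathbf f(a)$ be the derivatives of $u$, $h\circ\exp$, $\bar u$ in the
direction $a$. Put $\mathbf e_\sigma=\sum_i\sigma(a_i^*)\mathbf e(a_i)$, and
define $\mathbf h_\sigma$, $\mathbf f_\sigma$ in the same way. The Casimir
operator
\[
C_\sigma=4\mathbf h_\sigma^2+2(\mathbf e_\sigma\mathbf f_\sigma+\mathbf f_\sigma\mathbf e_\sigma)+1
\]
acts by $(k_\sigma-1)^2$ on the algebraic representation
$\bigotimes_\sigma\mathrm{Sym}^{k_\sigma-2}\otimes\det^{1-k_\sigma/2}$.

In the first two sections, $\Pi$ is an admissible unitary Banach
representation of $G$ over $E$, with a $G$-stable unit ball $\Pi^0$.
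\emph{We assume that each $C_\sigma$ acts by a scalar $c_\sigma$ on the locally
analytic vectors of $\Pi$.}

\subsection{Symbols of the Casimir operators}

Fix $J=J_c$. The module $M=\Hom_\cO(\Pi^0,\cO)$ is finitely generated over
$\cO[[J]]$ and has no $\varpi$-torsion. Write $M=P/\cR$ with $P$ finite free.
A bar denotes reduction modulo $\varpi$, so that $\bar M=\bar P/\bar\cR$ is
the dual of $\bar\pi=\Pi^0/\varpi$. We filter $\bar P$ by the powers of the
maximal ideal $\fm$ of $\F[[J]]$, and give $\bar\cR$ and $\bar M$ the induced
filtrations. The ring $\gr\F[[J]]$ is the polynomial ring over $\F$ in the
symbols $\se_i,\sh_i,\sff_i$ of the elements $g-1$, for $g$ in the above basis.
Put
\[
\se_\sigma=\sum_i\overline{\sigma(a_i^*)}\,\se_i,\qquad
\se'_\sigma=\sum_i\overline{\sigma(a_i^*)}\,\se_i^p,
\]
and define $\sh_\sigma,\sh'_\sigma,\sff_\sigma,\sff'_\sigma$ likewise.

\begin{prop}\label{symbols}
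For every $\sigma$, the polynomials
\[
Q_0=\sh_\sigma^2+\se_\sigma\sff_\sigma,\qquad
Q_1=2\sh_\sigma\sh'_\sigma+\se_\sigma\sff'_\sigma+\se'_\sigma\sff_\sigma,\qquad
Q_2=(\sh'_\sigma)^2+\se'_\sigma\sff'_\sigma
\]
act nilpotently on $\gr\bar M$.
\end{prop}

\begin{proof}
Let $q$ be a large power of $\#\F$. Elements of the distribution algebra
$D(J,E)$ are series in the ordered monomials in the $g-1$. Give it the
valuation with $\val(g-1)=1$ for $g$ in the basis and $\val(p)=q(p-1)$. By
\cite[Th.~4.5]{ST}, the graded ring is the commutative ring
$\F[\epsilon^{\pm1}]\otimes\gr\F[[J]]$, where $\epsilon$ is the symbol of
$\varpi$.

We first show that the symbol of every element of $D(J,E)\cR$ lies in
$\F[\epsilon^{\pm1}]\otimes\gr\bar\cR$. Choose $\rho_1,\dots,\rho_l\in\cR$ such
that the symbols of the $\bar\rho_i$ generate $\gr\bar\cR$. Take $q$ so large
that $\val(\varpi)$ exceeds their degrees. Then $\rho_i$ and $\bar\rho_i$ have
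the same symbol. Let $\rho\in\cR$. By completeness,
$\bar\rho=\sum\bar\lambda_i\bar\rho_i$, where each term has degree at least
$\deg\bar\rho\ge\val\rho$. Lift the $\bar\lambda_i$, lifting zero coefficients
to zero. Then $\rho-\sum\lambda_i\rho_i=\varpi\rho'$ has valuation at least
$\val\rho$, and $\rho'\in\cR$ because $M$ is torsion free. Iterating, we get
$\rho=\sum\lambda'_i\rho_i$ with $\val(\lambda'_i\rho_i)\ge\val\rho$ for all
$i$. This proves the assertion for $\cR[1/p]$, which is dense in $D(J,E)\cR$.

The module $D(J,E)\otimes M$ is dual to the space of locally analytic vectors
\cite[Th.~7.1]{ST}. Hence $C_\sigma-c_\sigma$ maps each basis vector of $P$
into $D(J,E)\cR$. In the series $\log g$, exactly two terms have minimal
valuation, namely $(g-1)^q/q$ and $(g-1)^{pq}/(pq)$. Let $\tau$ be the symbol
of $1/p$. Up to a power of $\tau$, the symbol of $\mathbf e_\sigma$ is
therefore $\se_\sigma^q+\tau(\se'_\sigma)^q$, and similarly for
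$\mathbf h_\sigma$ and $\mathbf f_\sigma$. For $q$ large the constant term of
$C_\sigma-c_\sigma$ does not contribute, and its symbol is a unit times
\[
Q_0^q+\tau Q_1^q+\tau^2Q_2^q .
\]
Comparing the powers of $\epsilon$, we see that each $Q_j^q$ kills
$\gr\bar M$.
\end{proof}

\begin{cor}\label{slice}
Let $\mathcal G=\gr\bar M/(\se_2,\dots,\se_d)\gr\bar M$. There is
$\kappa\ge0$ such that $\se_1^\kappa\mathcal G$ is finitely generated over
$\F[\se_1]$.
\end{cor}

\begin{proof}
Take a geometric point of the support of $\mathcal G$ at which $x=\se_1$ is
non-zero. There $\se_\sigma=x$ and $\se'_\sigma=x^p$. Eliminating
$\sff_\sigma$ and $\sff'_\sigma$ by means of $Q_0=Q_2=0$ gives
\[
0=Q_1=-x^{p+1}\bigl(\sh_\sigma/x-\sh'_\sigma/x^p\bigr)^2 .
\]
The matrix $(\overline{\sigma(a_i^*)})$ is invertible since $p$ is unramified.
So $\sh_i/x\in\F_p$ for all $i$, and $Q_0$ then determines the $\sff_i/x$. Such
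points therefore lie on finitely many lines through the origin.

Choose $\kappa$ such that $\se_1^\kappa\mathcal G$ has no $\se_1$-torsion. Its
support is contained in the union of these lines. Hence
$\se_1^\kappa\mathcal G/\se_1^{\kappa+1}\mathcal G$ has finite dimension, and
the graded Nakayama lemma applies.
\end{proof}

\subsection{Sums over the elements of trace zero}\label{sec:traces}

Let $N_1=u(\fo_1)$, and let $\pi$ be a smooth representation of $G$ killed by
a power of $p$. The space $\pi^{N_1}$ is a $\Lambda$-module, with $[\Tr x]$
acting as $u(x)$. Each of its elements is killed by a power of $X$. Define
\[
\Phi w=\sum_{x\in\fo_1/p\fo_1}u(x)\,t\,w\qquad(w\in\pi^{N_1}).
\]
We have $\Phi\lambda=\varphi(\lambda)\Phi$, so $\pi^{N_1}$ is a module over
the skew polynomial ring $\Lambda[\Phi]$. By induction,
$\Phi^kw=\sum_{x\in\fo_1/p^k\fo_1}u(x)t^kw$.

The group $J_c$ acts on $\fo$ by M\"obius transformations. For $g\in J_c$ and
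$x\in\fo$, we have $gu(x)=u(gx)\beta$ with $\beta\in J_c$ lower triangular.
Since $t^{-k}\beta t^k\in J_c$, every $w$ fixed by $J_c$ satisfies
\begin{equation}\label{mobius}
g\,u(x)t^kw=u(gx)t^kw\qquad(g\in J_c,\ x\in\fo,\ k\ge0).
\end{equation}

\begin{lem}\label{iota}
Let $w\in\bar\pi^{N_1}$ be fixed by $J=J_c$, and put $T=X^{p^c}$. For each
$k\ge0$ there is an $\F$-linear map $\iota_k:\bar P\to\F[[X]]$ such that:
\begin{enumerate}
\item the image of $y$ in $\bar M$ vanishes on $\F[[X]]\Phi^kw$ if and only if
$\omega_{k+c}$ divides $\iota_k(y)$;
\item $\iota_k(u(x)y)=[-\Tr x]\,\iota_k(y)$ for $x\in p^c\fo$;
\item $\iota_k(\fm^j\bar P)\subset T^j\F[[X]]$ and
$\iota_k(\fm^j\bar\cR)\subset T^{j-1}\omega_{k+c}\F[[X]]$ for all $j\in\Z$,
where $\fm^j=\F[[J]]$ for $j\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
The vector $u(x)t^kw$ depends only on $x$ modulo
$\mathfrak l=p^k\fo_1+p^{k+c}\fo$. The group $J$ permutes the cosets of
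$\mathfrak l$, because $gx-gx'\in(x-x')(1+p^c\fo)$. By \eqref{mobius}, the map
\[
\bar M\to\F[\fo/\mathfrak l],\qquad
\ell\mapsto\sum_{x\in\fo/\mathfrak l}\ell(u(x)t^kw)\,\delta_x
\]
is $J$-equivariant. As $\bar P$ is free, we can lift it to an
$\F[[J]]$-linear map $y\mapsto\mu_y$ from $\bar P$ to the $\F$-valued measures
on $\fo$. Put $\iota_k(y)=\int_\fo[-\Tr x]\,d\mu_y$. Then (2) is clear. If
$\ell$ is the image of $y$, then
\[
\iota_k(y)\equiv\sum_{i\bmod p^{k+c}}\ell([i]\Phi^kw)\,[-i]\bmod\omega_{k+c},
\]
which gives (1).

Let $\mathcal T$ be the additive group of functions $\fo\to\Zp$ given by
restricted power series over $\Zp$ in the $d$ coordinates. For $g\in J$ and
$\eta\in\mathcal T$ we have $\eta\circ g-\eta\in p^c\mathcal T$. Let
$\mathfrak a$ be the augmentation ideal of the group ring
$\F[p^c\mathcal T]$. Then $g$ acts trivially on
$\mathfrak a/\mathfrak a^2=p^c\mathcal T\otimes\F$, and hence on every
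$\mathfrak a^j/\mathfrak a^{j+1}$.

Map this group ring to the functions $\fo\to\F[[X]]$ by $\eta\mapsto[\eta]$,
and let $\mathcal F_j$ be $[-\Tr]$ times the image of $\mathfrak a^j$. Since
$\Tr\circ\,g-\Tr\in p^c\mathcal T$, we get
$\phi\circ g-\phi\in\mathcal F_{j+1}$ for $\phi\in\mathcal F_j$. Therefore
\[
\iota_k\bigl((g_1-1)\cdots(g_j-1)y\bigr)=\int\phi\,d\mu_y
\quad\text{for some }\phi\in\mathcal F_j .
\]
Each factor $[\eta]-1$, with $\eta\in p^c\mathcal T$, is divisible by $T$. So
the values of $\phi$ are divisible by $T^j$. Moreover, on a coset of
$\mathfrak l$, both $\Tr$ and such an $\eta$ are constant modulo $p^{k+c}$. So
$\phi$ is constant modulo $T^{j-1}\omega_{k+c}$ on each coset. If
$y\in\bar\cR$, every coset has measure zero for $\mu_y$. This proves (3).
\end{proof}

\begin{prop}\label{modp}
For every $w\in\bar\pi^{N_1}$, the module $W=\sum_k\F[[X]]\,\Phi^kw$ is
artinian over $\F[[X]]$.
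\end{prop}

\begin{proof}
Choose $c$ such that $J=J_c$ fixes $w$. By Lemma~\ref{iota}, the dual $W^\vee$
is the image of $(\iota_k)_k:\bar P\to\prod_k\F[[X]]/\omega_{k+c}$, compatibly
with the action of $\F[[T]]$. We first show that $T^CW^\vee$ is finitely
generated for some $C$.

Put $B_i=u(p^ca_i)-1$. Let $\delta$ bound the degrees of a set of generators
of $\gr\bar\cR$. By Corollary~\ref{slice}, choose $y_1,\dots,y_l\in\bar P$
whose symbols, of degrees $d_1,\dots,d_l$, generate $\se_1^\kappa\mathcal G$
over $\F[\se_1]$. For $y\in\fm^j\bar P$ there are then $\alpha_i\in\F$, zero if
$d_i>j+\kappa$, and $y'\in\fm^{j+\kappa+1}\bar P$, such that
\[
B_1^\kappa y-\sum_i\alpha_iB_1^{j+\kappa-d_i}y_i-y'
\ \in\ \sum_{i\ge2}B_i\bar P+\fm^{j+\kappa-\delta}\bar\cR .
\]
Apply $\iota_k$. The $B_i$ with $i\ge2$ act by zero, and $B_1$ acts by
$T_1=(1+T)^{-1}-1$, which is $T$ times a unit. We obtain
\[
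\iota_k(y)\equiv\sum_i\alpha_iT_1^{\,j-d_i}\iota_k(y_i)+T_1^{-\kappa}\iota_k(y')
\mod T^{j-\delta-1}\omega_{k+c}\F[[X]].
\]
Start with any $y\in\bar P$ and $j=0$, and repeat the process with $y'$. After
$N$ steps, the remainder lies in
$T^{-N\kappa}\iota_k(\fm^{N(\kappa+1)}\bar P)\subset T^N\F[[X]]$. The next step
adds coefficients in $T^{N-d_i}\F[[T]]$ and an error in
$T^{N-\delta-1}\omega_{k+c}\F[[X]]$. In the limit,
\[
\iota_k(y)\equiv\sum_i\beta_i\,\iota_k(y_i)\mod T^{-\delta-1}\omega_{k+c}\F[[X]],
\]
with $\beta_i\in T^{-d_i}\F[[T]]$ \emph{independent of $k$}. For
$C=\max(\delta+1,d_1,\dots,d_l)$, the module $T^CW^\vee$ is thus contained in
the $\F[[T]]$-span of the images of the $y_i$.

By duality, $T^CW$ is artinian. The chain $(X^iW)_i$ therefore stabilises at
an artinian submodule $W'$, which is divisible and stable under $\Phi$. It
remains to prove that $W/W'$ is finite.

Choose $j$ with $\omega_jW=W'$. By divisibility there is $w_0\in w+W'$ killed
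by $\omega_j$. Choose $c'>j$ such that $J_{c'}$ fixes $w_0$ and the finite set
$W'[\omega_{j+1}]$. Suppose that $w_k\in\Phi^kw+W'$ is killed by $\omega_j$ and
fixed by $J_{c'}$. Then $u(p^j\fo)$ fixes $w_k$. By \eqref{mobius}, $J_{c'}$
fixes every $u(x)tw_k$, and hence $\Phi w_k$. Pick $w'\in W'$ with
$\omega_jw'=\omega_j\Phi w_k$. Then
$\omega_{j+1}w'=\Phi(\omega_jw_k)=0$, so $J_{c'}$ fixes $w'$. The vector
$w_{k+1}=\Phi w_k-w'$ is again killed by $\omega_j$ and fixed by $J_{c'}$.

The $w_k$ generate $W/W'$ over $\F[[X]]$. They lie in $\bar\pi^{J_{c'}}$, which
is finite by admissibility. So $W/W'$ is finite.
\end{proof}

\subsection{Finite presentation}

Put $\Lambda_s=\Lambda/p^s$ and $I=\Lambda_s[1/X]/\Lambda_s$. The functor
$\Hom_\Lambda(\cdot,I)$ is an exact duality between artinian and finitely
generated $\Lambda_s$-modules. Write $\varphi^*W=\Lambda\otimes_{\varphi}W$.
As $\varphi$ is finite free, $\varphi^*I\simeq I$ and the duality commutes with
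$\varphi^*$.

\begin{lem}\label{fp}
Let $W$ be a finitely generated $\Lambda[\Phi]$-module which is an artinian
$\Lambda_s$-module. Let $D=\Hom_\Lambda(W,I)$.
\begin{enumerate}
\item The map $\Psi:D\to\varphi^*D$ dual to $1\otimes\Phi:\varphi^*W\to W$
becomes bijective after inverting $X$.
\item There is a finite $\Lambda$-submodule $W_0$, which may be taken to
contain any given element, such that $W$ is the quotient of
$\Lambda[\Phi]\otimes_\Lambda W_0$ by the left submodule generated by the
relations of the form
\[
w_0=\sum_i\lambda_i\Phi w_i\qquad(w_0,w_i\in W_0)
\]
that hold in $W$. In particular $W$ is finitely presented over
$\Lambda[\Phi]$.
\end{enumerate}
\end{lem}

\begin{proof}
The cokernel of $1\otimes\Phi$ is finite, so $\Psi[1/X]$ is injective. Its
source and target have the same finite length over $\Lambda_s[1/X]$, which
gives (1). It follows that the kernel of $1\otimes\Phi$ is killed by some
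$X^C$.

Take $W_0=W[X^N]$, where $N$ is a multiple of $p^s$, large enough that $W_0$
generates $W$ and $(p-1)N\ge C$. Since $\varphi(X)^N\equiv X^{pN}\bmod p^s$, we
have $\varphi^*W_0=(\varphi^*W)[X^{pN}]$. The inverse image of $W_0$ under
$1\otimes\Phi$ is killed by $X^{N+C}$, so it lies in $\varphi^*W_0$.

Consider a relation of degree $k\ge1$ in $\Phi$. Write it as
$w_0=\sum_{i<p}[i]\Phi z_i$, with $z_i\in\Lambda[\Phi]\otimes W_0$ of degree
less than $k$. The element $\sum[i]\otimes z_i$ of
$\varphi^*W=\bigoplus_{i<p}[i]\otimes W$ maps into $W_0$. Hence the image $w_i$
of $z_i$ in $W$ lies in $W_0$. Our relation follows from
$w_0=\sum[i]\Phi w_i$ and the relations $z_i=w_i$, which have smaller degree.
Induction on $k$ proves (2).
\end{proof}

\begin{thm}\label{artinian}
Let $\pi=\Pi^0/\varpi^i$. Every finitely generated $\Lambda[\Phi]$-submodule
$W$ of $\pi^{N_1}$ is artinian over $\Lambda$.
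\end{thm}

\begin{proof}
For $i=1$ this follows from Proposition~\ref{modp}. In general, the image of
$W$ in $\bar\pi$ is artinian, hence finitely presented over $\Lambda[\Phi]$ by
Lemma~\ref{fp}. So $W\cap\varpi\pi$ is finitely generated over
$\Lambda[\Phi]$. As $\varpi\pi\simeq\Pi^0/\varpi^{i-1}$, we conclude by
induction.
\end{proof}

\section{Periods attached to a Banach representation}

\subsection{From the trace to the norm}

Fix $s\ge1$ and put $\pi=\Pi^0/p^s$. Define a surjective homomorphism
\[
\nu:1+p\fo\to\Zp,\qquad \nu(a)=p^{-1}\log N_{K/\Q_p}(a).
\]
Let $U=\ker\nu$ and $U_n=U\cap(1+p^{n+1}\fo)=\exp(p^{n+1}\fo_1)$. The space
$\pi^U$ of vectors fixed by $h(U)$ is a $\Lambda$-module, with $[\nu(a)]$ acting
as $h(a)$. Put $g_n=u(1)t^{n+1}$. Let $\pi_n$ be the $\Lambda$-submodule of
$\pi^{N_1}$ fixed by $u(p^{n+1}\fo)$ and $h(1+p^{n+1}\fo)$. The $\pi_n$
increase, and their union is $\pi^{N_1}$.

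\begin{lem}\label{transfer}
For $w\in\pi_n$, the vector $g_nw$ is fixed by $h(U_n)$. The map
\[
j_n:\pi_n\to\pi^U,\qquad j_n(w)=\sum_{a\in U/U_n}h(a)g_nw
\]
satisfies $j_n(\lambda w)=\varphi^n(\lambda)j_n(w)$ for $\lambda\in\Lambda$. If
$w\in\pi_{n-1}$, then $\Phi w\in\pi_n$ and $j_n(\Phi w)=j_{n+1}(w)$.
\end{lem}

\begin{proof}
For $a=1+p^{n+1}x$ we have
\[
h(a)g_n=g_nu(x)h(a),\qquad p^{-n}\nu(a)\equiv\Tr x\bmod p^{n+1}.
\]
So $h(a)g_nw=g_n[p^{-n}\nu(a)]w$ for $w\in\pi_n$. Since $\nu$ maps
$1+p^{n+1}\fo$ onto $p^n\Zp$, the first two assertions follow.

Let $w\in\pi_{n-1}$. Each $u(x)tw$ is fixed by $u(p^{n+1}\fo)$ and by
$h(1+p^{n+1}\fo)$, so $\Phi w\in\pi_n$. Suppose that $a=1+p^{n+1}x$ lies in
$U_n$. Then $\Tr x\in p^{n+1}\Zp$, and $x'=x-(\Tr x)a_1\in\fo_1$ satisfies
\[
h(a)g_{n+1}w=g_nu(x)tw=g_nu(x')tw .
\]
The map $a\mapsto x'$ induces a bijection from $U_n/U_{n+1}$ to
$\fo_1/p\fo_1$. Summing over $U_n/U_{n+1}$ and then over $U/U_n$ gives
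$j_{n+1}(w)=j_n(\Phi w)$.
\end{proof}

\subsection{Construction of the periods}

Let $v\in\pi$ be fixed by $u(\fo)$, so that $Xv=0$. For $n$ large, $j_n(v)$ is
defined and is killed by $\omega_n$. For a $\Zp$-linear form
$\ell:\pi^U\to\Z/p^s$, put
\[
\theta_n(\ell)=\sum_{i\bmod p^n}\ell\bigl([-i]j_n(v)\bigr)\,[i]\ \in\Lambda_s/\omega_n .
\]

\begin{thm}\label{factor}
There are integers $r,m$, a matrix $A\in M_r(\Lambda)$ with
$\det A\notin p\Lambda$, and a column $b\in\Zp^r$, depending only on $\pi$ and
$v$, such that for every $\ell$ there is a row $L\in\Lambda^r$ with
\[
\theta_n(\ell)=L\,\varphi^m(A)\cdots\varphi^{n-1}(A)\,b
\quad\text{in }\Lambda_s/\omega_n\qquad(n\ge m).
\]
\end{thm}

\begin{proof}
By Theorem~\ref{artinian}, we may apply Lemma~\ref{fp} to $W=\Lambda[\Phi]v$.
Choose generators $y_1,\dots,y_r$ of $D$, and view them as a column
$\mathbf y:W\to I^r$. Expressing the $\Psi(y_i)$ in terms of the
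$1\otimes y_j$ gives a matrix $A\in M_r(\Lambda)$ with
$\mathbf y(\Phi w)=A\,\varphi(\mathbf y(w))$. Since $Xv=0$, we have
$\mathbf y(v)=b/X$ with $b\in\Zp^r$. Hence
\begin{equation}\label{additive}
\mathbf y(\Phi^kv)=A\,\varphi(A)\cdots\varphi^{k-1}(A)\,b/\omega_k .
\end{equation}

We may add to each row of $A$ any relation among the $1\otimes y_j$. After
tensoring with $\F_p((X))$, the map $\Psi$ is bijective. So the affine space of
all matrices over $\F_p((X))$ representing it contains an invertible matrix.
The reductions of our possible choices of $A$ form a coset of a lattice in this
space, and are therefore Zariski dense in it. We may thus assume that
$\det A\notin p\Lambda$.

Take $W_0\ni v$ as in Lemma~\ref{fp}, and $m\ge1$ with $W_0\subset\pi_{m-1}$.
By Lemma~\ref{transfer}, the formula
\[
\lambda\Phi^k\otimes w\longmapsto\varphi^m(\lambda)\,j_{m+k}(w)
\]
defines a $\varphi^m$-semilinear map from $\Lambda[\Phi]\otimes_\Lambda W_0$ to
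$\pi^U$. Take a defining relation $w_0=\sum\lambda_i\Phi w_i$ and multiply it
on the left by $\Phi^k$. The difference of its two sides is sent to
\[
j_{m+k}(w_0)-\sum_i\varphi^{m+k}(\lambda_i)j_{m+k+1}(w_i)
=j_{m+k}\Bigl(w_0-\sum_i\lambda_i\Phi w_i\Bigr)=0 .
\]
We obtain a $\Lambda$-linear map $\mathbf j:(\varphi^m)^*W\to\pi^U$ with
$\mathbf j(1\otimes\Phi^kv)=j_{m+k}(v)$ for all $k\ge0$.

Finally, for $w\in\pi^U$ killed by $\omega_n$, put
$\tilde\ell(w)=\omega_n^{-1}\sum_{i\bmod p^n}\ell([-i]w)[i]\in I$. This does
not depend on $n$, and $\tilde\ell$ is $\Lambda$-linear. So
$\tilde\ell\circ\mathbf j$ is an element $\sum L_i\otimes y_i$ of
$(\varphi^m)^*D$. Evaluating it at $1\otimes\Phi^{n-m}v$ gives
\[
\theta_n(\ell)/\omega_n=L\,\varphi^m\bigl(\mathbf y(\Phi^{n-m}v)\bigr),
\]
and we conclude by \eqref{additive}.
\end{proof}

\subsection{Values at roots of unity}

Let $\zeta_n$ be primitive $p^n$-th roots of unity with
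$\zeta_{n+1}^p=\zeta_n$. Put $X_n=\zeta_n-1$.

\begin{prop}\label{values}
Let $A\in M_r(\Lambda)$ with $\det A\notin p\Lambda$, and let $b\in\Zp^r$. Let
$L$ be a row of power series with coefficients in the integers of a finite
extension of $\Q_p$. Put
\[
x_n=L(X_n)\,A(X_{n-m})\cdots A(X_1)\,b .
\]
For every $s$ there are periodic rational sequences $(\mu_n)$, $(\lambda_n)$
with $\min(s,\ord x_n)=\mu_n+\lambda_np^{-n}$ for $n$ large.
\end{prop}

\begin{proof}
Let $\varepsilon=(\zeta_n)_n\in\cO_{\Cp^\flat}$, and denote Teichm\"uller lifts
by $\langle\cdot\rangle$. Embed $\Lambda$ in
\[
R=W(\cO_{\Cp^\flat})[1/\langle\varepsilon-1\rangle]
\]
by $X\mapsto\langle\varepsilon\rangle-1$. This is compatible with $\varphi$.
Composing $\varphi^{-n}$ with Fontaine's map gives ring homomorphisms
$\ev_n:R\to\Cp$. They satisfy $\ev_n(X)=X_n$ and
$\ev_n\circ\,\varphi=\ev_{n-1}$. For each $y\in R$ there is $C$ with
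$\ord\ev_n(y)\ge-Cp^{-n}$ for all $n$.

Put $s'=s+1$. The matrix $A$ defines an \'etale $\varphi$-module over
$\Lambda_{s'}[1/X]$. By \cite[A.1.2]{Fon}, it is trivialised by a finite
unramified extension $\mathcal B$ of this ring inside
$R/p^{s'}=W_{s'}(\Cp^\flat)$. So there is $Y\in M_r(R)$, whose reduction lies
in $\mathrm{GL}_r(\mathcal B)$, with $A\varphi(Y)\equiv Y\bmod p^{s'}$. Put
$Y_n=\ev_n(Y)$. For $n\ge n_0$, say, $Y_n$ is invertible, the entries of $Y_n$
and $Y_n^{-1}$ have valuation at least $-1/4$, and
\[
A(X_n)Y_{n-1}=Y_n\bigl(1+O(p^{s'-1/2})\bigr).
\]
These relations telescope. With $\alpha=Y_{n_0}^{-1}A(X_{n_0})\cdots A(X_1)b$,
they give
\[
A(X_n)\cdots A(X_1)b=Y_n\alpha+O(p^s).
\]
Expand the coefficients of $L$ in a basis over $\Zp$. For $n$ large we find
\begin{equation}\label{finitesum}
x_n=\sum_j\alpha_j\ev_n(\beta_j)+O(p^s).
\end{equation}
The sum is finite, the $\alpha_j\in\Cp$ have valuation at least $-1/4$, and
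the $\beta_j\in R$ reduce into $\mathcal B$. For $n$ large, \eqref{finitesum}
remains true if the $\beta_j$ are changed modulo $p^{s'}$.

Write the residue field of $\mathcal B$ as $\F'((z))$, with $\F'$ finite, and
lift $z$ to $Z\in\mathcal B$. Then $\mathcal B=W_{s'}(\F')((Z))$. Write
$Z\equiv\langle z\rangle(1+py)$ with $y\in R$, and put
$u_i=\sum_{l<s'}\binom il(py)^l$ for $i\in\Z$. We may take
\[
\beta_j=\sum_{i\gg-\infty}c_{ij}\langle z\rangle^iu_i ,
\]
with the $c_{ij}$ in a fixed finite subset of $W(\F')$. The series converges in
$R$, because the $u_i$ have a common denominator. The sum in
\eqref{finitesum} becomes
\[
\sum_i\gamma_{i,n}\ev_n(\langle z\rangle)^i\ev_n(u_i),\qquad
\gamma_{i,n}=\sum_j\alpha_j\varphi^{-n}(c_{ij}).
\]
For $n$ large, all the $\ev_n(u_i)$ are units. Also
$\ord\ev_n(\langle z\rangle)=\eta p^{-n}$ for a rational number $\eta>0$. The
$\gamma_{i,n}$ take finitely many values and depend only on $i$ and on the
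class of $n$ modulo $[\F':\F_p]$.

Fix such a class. If all the $\gamma_{i,n}$ vanish, so does the sum. Otherwise
let $\mu$ be the minimum of the $\ord\gamma_{i,n}$, and let $i_0$ be the first
index attaining it. For $n$ large, the term $i_0$ has smaller valuation than
all the others. The sum then has valuation $\mu+i_0\eta p^{-n}$. Taking the
minimum with $s$ finishes the proof.
\end{proof}

\section{Consequences}

\subsection{Completed cohomology}

We return to the form $f$ of Theorem~\ref{main}, and enlarge $E$ so that it
contains the Hecke eigenvalues. Fix a neat tame level $\mathcal K^p$ under which
$f$ is invariant. For $J\subset G$ compact open, put
\[
Y(J)=\mathrm{PGL}_2(F)\backslash\mathrm{PGL}_2(\mathbb A_F)/
\mathcal K^pJ\,\mathrm{PSO}(2)^d .
\]
Let $\fM$ be the maximal ideal of the spherical Hecke algebra attached to $f$.

We use the following theorem of Caraiani and Tamiozzo \cite[Th.~A]{CT}. If $p$
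is odd and the residual representation has non-solvable image, then the
$\fM$-part of the mod $p$ cohomology of a Hilbert modular variety for
$\mathrm{GL}_2$ of neat level is concentrated in degree $d$, and agrees with the
$\fM$-part of the cohomology with compact supports. Each $Y(J)$ has such a
variety as a finite Galois cover. By Hochschild--Serre, the agreement and the
vanishing below degree $d$ hold for $Y(J)$. Poincar\'e duality then gives the
vanishing above degree $d$.

Let $\widetilde H$ be the $\fM$-part of completed cohomology in degree $d$, with
coefficients in $\cO$ \cite{Em06}. It follows from the above that
$\widetilde H$ is the unit ball of an admissible Banach representation of $G$,
and that
\begin{equation}\label{control}
(\widetilde H/p^s)^J=H^d_c(Y(J),\cO/p^s)_\fM,\qquad
\Hom_J(V,\widetilde H[1/p])=H^d_c(Y(J),V^\vee)_\fM
\end{equation}
for every algebraic representation $V$. It also follows that
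$H^1(J_1,\widetilde H/\varpi)=0$. So the dual of $\widetilde H$ is finite free
over $\cO[[J_1]]$.

Let $\Pi\subset\widetilde H[1/p]$ be the Hecke eigenspace of $f$, and put
$\Pi^0=\Pi\cap\widetilde H$. The next statement is an instance of the main
result of Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS25}, whose argument
we recall.

\begin{prop}\label{infchar}
Each $C_\sigma$ acts by a scalar on the locally analytic vectors of $\Pi$.
\end{prop}

\begin{proof}
The universal deformation ring of the residual representation, with
ramification restricted to $p$ and the level, acts on $\widetilde H$. The
traces of Frobenius elements act as Hecke operators. Write this ring as a
quotient of $\cO[[Z_1,\dots,Z_g]]$. The discriminant of the $\sigma$-component
of the Sen polynomial is an analytic function on the generic fibre \cite{BC}.
Lift it to a series $\Delta_\sigma$ converging on the open unit polydisc.

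On the dual of $\widetilde H$, the $Z_i$ act by commuting matrices over
$\cO[[J_1]]$, and some power of each has entries in the maximal ideal. These
matrices are therefore topologically nilpotent for every norm defining
$D(J_1,E)$. So $\Delta_\sigma$ defines a continuous endomorphism of the locally
analytic vectors of $\widetilde H[1/p]$. It acts on each Hecke eigenvector by
its value at the corresponding point.

By \eqref{control}, after extension of scalars the $J_1$-algebraic vectors are
spanned by eigenvectors coming from cusp forms. For a form of weight $(k'_\sigma)$, the
$\sigma$-Hodge--Tate weights differ by $k'_\sigma-1$ \cite{Kis}. So
$\Delta_\sigma=C_\sigma$ on the algebraic vectors. These are dense in the
locally analytic vectors: by freeness, the latter are tuples of locally
analytic functions on $J_1$, among which polynomials are dense by Amice's
theorem. Hence $\Delta_\sigma=C_\sigma$ everywhere, and on $\Pi$ this operator
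is a scalar.
\end{proof}

\subsection{Mazur--Tate elements}\label{sec:MT}

Let $V=\bigotimes_\sigma\mathrm{Sym}^{k_\sigma-2}\otimes\det^{1-k_\sigma/2}$,
with the lattice $V^0$ spanned by monomials. Let $e_0$ be the monomial fixed by
the diagonal torus. Let $e_+$ be the highest weight component of $u(-1)e_0$.
The element $t$ acts on $e_+$ by $p^{w_f}$, and on the other weight spaces by
smaller powers of $p$. Hence
\begin{equation}\label{hw}
p^{(n+1)w_f}g_n^{-1}e_0\equiv e_+\bmod p^{n+1}V^0 .
\end{equation}

The newform $f$ has $2^d$ cohomology classes, one for each sign at infinity.
Divide them by periods so that they become $E$-rational, and add them. By
\eqref{control}, the sum is a map $\xi:V\to\Pi$ commuting with $u(\fo)$ and
$h(\fo^\times)$. We scale it so that $\xi(V^0)\subset\Pi^0$. Translation of
cohomology classes by $g\in G$ corresponds to $g\cdot\xi=g\,\xi\,g^{-1}$. Put
\[
v=\xi(e_+),\qquad
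v_n=p^{(n+1)w_f}\sum_{a\in U/U_n}\bigl(h(a)g_n\cdot\xi\bigr)(e_0).
\]
The vector $v$ is fixed by $u(\fo)$. The vector $v_n$ lies in $(\Pi^0)^U$ and is
killed by $\omega_n$. By \eqref{hw}, for each $s$ and all large $n$,
\begin{equation}\label{vn}
v_n\equiv j_n(v)\bmod p^s .
\end{equation}

By class field theory, $\nu$ extends to a homomorphism
$\nu_F:\mathbb A_F^\times/F^\times\to\Gamma\simeq\Zp$. We take for $\gamma$ the
generator corresponding to $1$. Given $\psi$, let $g^p$ be the adelic unipotent
element whose entry generates the inverse of the conductor of $\psi$ at the
primes not above $p$ where $\psi$ ramifies, and is zero elsewhere. Let $U^p$ be
an open subgroup of the units away from $p$, on which $\psi$ is trivial, with
$h(U^p)\subset g^p\mathcal K^p(g^p)^{-1}$. The Lie group
\[
\mathcal C=\ker\nu_F/U^pU
\]
has dimension $d$. The maps $y\mapsto h(y)g^p$ from $\mathcal C$ to the
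$Y(h(U)J_c)$ are proper, and compatible as $c$ varies. By \eqref{control},
integration over $\mathcal C$ against $\psi$ defines compatible linear forms
\[
\ell_\psi:(\widetilde H/p^s)^U\to\cO_\psi/p^s ,
\]
where $\cO_\psi$ is the ring of integers of $E(\psi)$. Passing to the limit over
$s$, we set
\[
\theta_n^\psi=\sum_{i\bmod p^n}\ell_\psi([-i]v_n)\,[i]\ \in\cO_\psi[X]/\omega_n .
\]

Let us check the interpolation property \eqref{Lalg}, which is the classical
formula of Birch and Manin (see \cite{Man}, \cite[\S4]{BH}). Let $\chi$ have
order $p^n>1$, and put $\eta=\psi\chi^{-1}$. Unfolding the two sums shows that
$\theta_n^\psi(\chi(\gamma)-1)$ is $p^{(n+1)w_f}$ times the integral of
$\eta\cdot(g^pg_n\cdot\xi)(e_0)$ over
$F^\times\backslash\mathbb A_F^\times/U^p(1+p^{n+1}\fo)$. Only one sign
contributes. Up to a fixed non-zero constant, the integral is
$\#(\fo/p^{n+1})^\times$ times Hecke's zeta integral at the centre.

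Away from $p$, the local integrals give the Euler factors in \eqref{Lalg}, up to
a fixed non-zero constant and a root of unity. At $p$, let $\mathcal W$ be the
Whittaker newvector and $\mathrm e$ the additive character. The local integral
is
\[
\int_{K^\times}\mathrm e(y)\,\mathcal W(h(p^{n+1}y))\,\eta(y)\,d^\times y .
\]
Since $\eta$ has conductor $p^{n+1}$ at each prime above $p$, only
$y\in p^{-n-1}\fo^\times$ contributes. The result is
$G_p(\eta)/\#(\fo/p^{n+1})^\times$, up to a root of unity. Absorbing the
constants in $\Omega_\psi$ gives \eqref{Lalg}.

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{infchar}, the first two sections apply to $\Pi$. The module
$\pi=\Pi^0/p^s$ injects into $\widetilde H/p^s$. Apply Theorem~\ref{factor} to
$v$ and to the coordinates of $\ell_\psi$ in a $\Zp$-basis of $\cO_\psi$. We may
increase $m$, absorbing the first factors in $L$, so that \eqref{vn} holds for
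$n\ge m$. This gives (1).

Evaluate (1) at $X=\chi_n(\gamma)-1$ and apply Proposition~\ref{values}. This
gives (2).

If $\ord\cL(\psi,\chi_n)$ does not tend to infinity, choose $s$ strictly larger
than its lower limit. In (2) we then have $\mu_n<s$ on some residue class, and
(3) follows.
\end{proof}

\subsection{Example of elliptic curves}

Let $f$ come from an elliptic curve over $F$ whose mod $p$ representation has
non-solvable image, and take $\psi=1$. The class $\xi$ can be chosen rational
over $\Q$. By Galois conjugation, $o_n=\ord\cL(1,\chi)$ then depends only on the
order $p^n$ of $\chi$.

\begin{cor}
The sequence $(o_n)$ has finitely many limit points in each bounded interval,
and they are rational. If $(o_n)_{n\ge n_0}$ is bounded, there are
$\lambda\in\Q$ and periodic rational sequences $(\mu'_n)$, $(\nu'_n)$ such that,
for $n$ large,
\[
\ord\prod_{\chi}\cL(1,\chi)=\mu'_np^n+\lambda n+\nu'_n ,
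\]
where $\chi$ runs over the characters of $\Gamma$ of order between $p^{n_0}$ and
$p^n$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{main}(2). For the second, take
$s$ larger than all the $o_k$ with $k\ge n_0$, and sum
$(p-1)p^{k-1}(\mu_k+\lambda_kp^{-k})$ over $k\le n$.
\end{proof}

Under the conjecture of Birch and Swinnerton-Dyer, this product governs the
growth of the $p$-part of the Tate--Shafarevich group in the tower.

The bounded case does occur at inert supersingular primes. Let $F$ be real
quadratic with $p$ inert, and take the base change of a curve over $\Q$ with
good reduction at $p$ and $a_p=0$. The $L$-function factors. Pollack's theorem
\cite{Pol}, applied to the curve and to its quadratic twist, gives for $n$ large
\[
o_n=\mu^\pm+\frac{2\lfloor p^n/(p+1)\rfloor+\lambda^\pm}{(p-1)p^{n-1}},
\]
with the sign given by the parity of $n$. With N\'eron periods, $\mu^\pm=0$ for
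large $p$ by \cite{GZ}, and $o_n$ tends to $2p/(p^2-1)$. For a general curve over
$F$ there is no such factorisation of the $L$-function, and
Theorem~\ref{main} takes its place.

\begin{thebibliography}{99}
\bibitem{BH} J. Bergdall and D. Hansen, \emph{On $p$-adic $L$-functions for
Hilbert modular forms}, Mem. Amer. Math. Soc. \textbf{298} (2024).
\bibitem{BC} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de
Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008).
\bibitem{Br} C. Breuil, \emph{Induction parabolique et
$(\varphi,\Gamma)$-modules}, Algebra Number Theory \textbf{9} (2015).
\bibitem{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen,
\emph{Conjectures and results on modular representations of $\mathrm{GL}_n(K)$
for a $p$-adic field $K$}, Mem. Amer. Math. Soc. (2025).
\bibitem{BL} K. B\"uy\"ukboduk and A. Lei, \emph{Integral Iwasawa theory of
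Galois representations for non-ordinary primes}, Math. Z. \textbf{286} (2017).
\bibitem{CT} A. Caraiani and M. Tamiozzo, \emph{On the \'etale cohomology of
Hilbert modular varieties with torsion coefficients}, Compos. Math.
\textbf{159} (2023).
\bibitem{Col} P. Colmez, \emph{$(\varphi,\Gamma)$-modules et repr\'esentations
du mirabolique de $\mathrm{GL}_2(\Q_p)$}, Ast\'erisque \textbf{330} (2010).
\bibitem{DPS23} G. Dospinescu, V. Pa\v{s}k\=unas and B. Schraen,
\emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands
correspondence}, J. Reine Angew. Math. \textbf{801} (2023).
\bibitem{DPS25} G. Dospinescu, V. Pa\v{s}k\=unas and B. Schraen,
\emph{Infinitesimal characters in arithmetic families}, Selecta Math. (2025).
\bibitem{Em06} M. Emerton, \emph{On the interpolation of systems of eigenvalues
attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).
\bibitem{Em08} M. Emerton, \emph{On a class of coherent rings, with applications
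to the smooth representation theory of $\mathrm{GL}_2(\Q_p)$ in characteristic
$p$}, preprint (2008).
\bibitem{Fon} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques des corps
locaux I}, The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem{GZ} H. Geng and S. Zhai, \emph{On Greenberg's conjecture for elliptic
curves}, arXiv:2612.29268.
\bibitem{Kis} M. Kisin, \emph{Potentially semi-stable deformation rings},
J. Amer. Math. Soc. \textbf{21} (2008).
\bibitem{Kur} M. Kurihara, \emph{On the Tate Shafarevich groups over cyclotomic
fields of an elliptic curve with supersingular reduction I}, Invent. Math.
\textbf{149} (2002).
\bibitem{LLZ} A. Lei, D. Loeffler and S. L. Zerbes, \emph{Wach modules and
Iwasawa theory for modular forms}, Asian J. Math. \textbf{14} (2010).
\bibitem{Man} Yu. I. Manin, \emph{Non-archimedean integration and
Jacquet--Langlands $p$-adic $L$-functions}, Russian Math. Surveys \textbf{31}
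(1976).
\bibitem{PS} J. Park and S. Shahabi, \emph{Plus/minus $p$-adic $L$-functions for
Hilbert modular forms}, J. Algebra \textbf{342} (2011).
\bibitem{PR03} B. Perrin-Riou, \emph{Arithm\'etique des courbes elliptiques \`a
r\'eduction supersinguli\`ere en $p$}, Experiment. Math. \textbf{12} (2003).
\bibitem{PR23} B. Perrin-Riou, \emph{Note sur les p\'eriodes d'Iwasawa
associ\'ees \`a un $\varphi$-module filtr\'e}, arXiv preprint (January 2023).
\bibitem{Pol} R. Pollack, \emph{On the $p$-adic $L$-function of a modular form
at a supersingular prime}, Duke Math. J. \textbf{118} (2003).
\bibitem{PW} R. Pollack and T. Weston, \emph{Mazur--Tate elements of
nonordinary modular forms}, Duke Math. J. \textbf{156} (2011).
\bibitem{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic
distributions and admissible representations}, Invent. Math. \textbf{153}
(2003).
\bibitem{Sor} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach
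representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion
units}, arXiv:2602.08856.
\bibitem{Spr} F. Sprung, \emph{On pairs of $p$-adic $L$-functions for weight-two
modular forms}, Algebra Number Theory \textbf{11} (2017).
\end{thebibliography}
\end{document}
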